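\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theoint}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\loc}{loc}

\title[A short proof of radial soliton resolution]{A short proof of soliton resolution for the radial critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Radial solutions of the focusing energy-critical wave equation that stay bounded in the energy space decompose asymptotically into rescaled ground states and a radiation term. In odd dimensions $N\geq 5$ this is a theorem of Duyckaerts, Kenig and Merle. We give a short proof that relies only on the local Cauchy theory and on the asymptotics of free waves.

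Integration along characteristics shows that every limit of rescalings of the solution satisfies a scale-invariant pointwise gradient bound. The main point is that a solution with this bound is stationary, which we deduce from one multiplier identity. No modulation analysis, channel of energy, or resolution along a sequence of times is needed. An appendix extends the proof to all dimensions $N\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns real-valued radial solutions of the equation
\begin{equation}
\label{NLW}
\partial_t^2u-\Delta u=|u|^{\frac{4}{N-2}}u,\qquad x\in\RR^N,\quad N\geq 3,
\end{equation}
such that $\vec u=(u,\partial_tu)$ takes its values in $\HHH=\dot H^1(\RR^N)\times L^2(\RR^N)$. For $\lambda>0$, write $v_{(\lambda)}(x)=\lambda^{1-N/2}v(x/\lambda)$. The map $u(t)\mapsto u(t/\lambda)_{(\lambda)}$ preserves the equation, the norm of $\HHH$, and the conserved energy
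$$\frac12\int|\nabla_{t,x}u|^2\,dx-\frac{N-2}{2N}\int|u|^{\frac{2N}{N-2}}\,dx.$$
The nonzero radial stationary solutions in $\dot H^1$ are the functions $\pm W_{(\lambda)}$, where
$$W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{1-\frac N2}.$$
Soliton resolution is the statement that these functions and a radiation term account for the whole asymptotic behaviour of a solution that is bounded in $\HHH$.

In the radial case, the resolution was first obtained along one sequence of times: see \cite{DKM12} for $N=3$, \cite{CKLS} for $N=4$, \cite{Rod} for odd $N$, and \cite{JK} for $N=6$. Duyckaerts, Kenig and Merle proved it for all times when $N=3$ \cite{DKM13}, and then for odd $N\geq5$ \cite{DKM23}. The latter proof starts from \cite{Rod}. It uses exterior energy bounds for the linearized equation \cite{DKM20} and decay estimates for non-radiative solutions \cite{DKM21} to reach a differential system for the scaling parameters, whose study rules out repeated collisions. Dimensions $4$ and $6$ were treated in \cite{DKMM} and \cite{CDKM}. Jendrej and Lawrie \cite{JL} found another proof, valid for all $N\geq4$, in which a localized virial inequality replaces the exterior energy bounds. It also goes through the sequential resolution, and it requires a selection of collision intervals and a refined modulation analysis near multisolitons. More recently, Chen, Holmer and Shen \cite{CHS} proved, for global solutions in dimension $3$ without symmetry, a resolution along a subsequence of any prescribed sequence of times.

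Our purpose is to give an elementary proof of the main theorem of \cite{DKM23}.

\begin{theo}
\label{T:resolution}
Let $N\geq5$ be odd. Let $u$ be a radial solution of \eqref{NLW} with maximal forward interval of existence $[0,T_+)$, and suppose that $\sup_{0\leq t<T_+}\|\vec u(t)\|_{\HHH}<\infty$. Then one can find an integer $J\geq0$, signs $\iota_1,\ldots,\iota_J\in\{\pm1\}$, and positive continuous functions $\lambda_1,\ldots,\lambda_J$ defined near $T_+$, with $\lambda_{j+1}(t)/\lambda_j(t)\to0$ as $t\to T_+$ for $1\leq j<J$, such that
$$\lim_{t\to T_+}\Big\|\vec u(t)-\vec v(t)-\sum_{j=1}^J\big(\iota_jW_{(\lambda_j(t))},0\big)\Big\|_{\HHH}=0,$$
where:
\begin{itemize}
\item if $T_+<\infty$, then $\vec v(t)=(v_0,v_1)$ is a fixed element of $\HHH$, $J\geq1$, and $\lambda_1(t)/(T_+-t)\to0$;
\item if $T_+=\infty$, then $\vec v=\vec v_L$ for a finite energy solution $v_L$ of the free wave equation, and $\lambda_1(t)/t\to0$ if $J\geq1$.
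\end{itemize}
\end{theo}

We derive Theorem \ref{T:resolution} from a rigidity statement.

\begin{theo}
\label{T:rigidity}
Let $N\geq5$ be odd. Let $U$ be a radial, locally Lipschitz function on $\RR\times(\RR^N\setminus\{0\})$ that solves \eqref{NLW} there in the sense of distributions. Suppose that $\vec U\in L^\infty(\RR,\HHH)$ and that, almost everywhere,
\begin{equation}
\label{gradient}
|\nabla_{t,x}U(t,x)|\leq C|x|^{-N/2}.
\end{equation}
Then $U=0$, or $U=\pm W_{(\lambda)}$ for some constant $\lambda>0$.
\end{theo}

The bound \eqref{gradient} expresses that $U$ has neither incoming nor outgoing radiation. Nothing is assumed at $x=0$ beyond the boundedness of the norm, so the hypotheses pass to weak limits. This is why we can do without profile decompositions and perturbation theory. Theorem \ref{T:rigidity} applies to every limit of rescalings of $u$, including those at the self-similar scale. It gives the decomposition in $L^{2N/(N-2)}$ for all times, and a virial identity then gives it in $\HHH$.

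To prove Theorem \ref{T:rigidity}, we use a multiplier identity in two opposite light cones whose vertices are sent to $t=\mp\infty$. It shows that $\partial_tU=0$ provided $|x|^{N/2-1}U$ decays like $|x|^{-\beta}$ in $\{|x|\geq|t|\}$ for some $\beta>1/2$. If the decay were slower, a normalized limit of $U$ at infinity would be an explicit solution of the free wave equation. In odd dimension the only possible rate is then $\beta=1/2$, and the same identity excludes it. The interaction between solitons is never computed.

Several ingredients are borrowed. The plan of proving the resolution by classifying non-radiative limits is due to Duyckaerts, Kenig and Merle \cite{DKM13,DKM23}; see also \cite{DKMM}. For global solutions in the energy class, Theorem \ref{T:rigidity} amounts to the inelasticity of collisions \cite[Theorem 2]{DKM23}, which is there a byproduct of the resolution. Lemma \ref{L:linear} is a pointwise variant of the classification in \cite{KLLS}, and the decay of non-radiative solutions at infinity was first studied in \cite{DKM21}. The change of unknown that makes \eqref{NLW} resemble an equivariant wave map equation is used in \cite{CKLS,JK}. Integration along characteristics is classical for wave maps \cite{CTZ}, and is used for radiation fields in high dimensions in \cite{Shen}. The multiplier of Lemma \ref{L:monotonicity} comes from the theory of wave maps \cite{Tao,ST}, and a related Morawetz estimate for \eqref{NLW} appears in \cite{DJKM}. An integrated estimate that uses both time directions is also central to \cite{CHS}. The compactness argument of Lemma \ref{L:blowdown} is of a kind familiar in elliptic theory, see for instance \cite{Simon}. Removing the last error term by virial identities is an idea of Jia and Kenig \cite{JK}. Our contribution is the direct proof of Theorem \ref{T:rigidity}, and the observation that this form of rigidity suffices for the whole resolution.

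Section \ref{S:preliminaries} rewrites the equation in one space dimension and states the two results that we quote. Theorem \ref{T:rigidity} is proved in Section \ref{S:rigidity}. In Section \ref{S:reduction} we apply it to rescalings of $u$ and identify the radiation term. Section \ref{S:end} completes the proof of Theorem \ref{T:resolution}. The assumption on $N$ is used only in Subsection \ref{SS:proof_rigidity}. The appendix, which is not needed for Theorem \ref{T:resolution}, removes it.

\section{Preliminaries}
\label{S:preliminaries}

\subsection{Notations}
Let $r=|x|$, $\Omega=\RR_t\times(0,\infty)_r$, and
$$k=\frac{N-2}2,\qquad p=\frac{2N}{N-2}=2+\frac2k,\qquad \kappa=k^2-\frac14.$$
Subscripts $t$ and $r$ denote partial derivatives. In terms of $\psi=r^ku$, equation \eqref{NLW} reads, for $r>0$,
\begin{equation}
\label{eq_psi}
\psi_{tt}-\psi_{rr}-\frac{\psi_r}r+\frac{f(\psi)}{r^2}=0,\qquad f(\psi)=k^2\psi-|\psi|^{2/k}\psi.
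\end{equation}
We set $F(\psi)=\frac{k^2}2\psi^2-\frac1p|\psi|^p$, so that $F'=f$. For a pair $\vec\psi=(\psi,\psi_t)$ of functions of $r$, let
\begin{gather*}
q=q[\psi]=k^2\psi^2+r^2(\psi_r^2+\psi_t^2),\qquad D_\pm\psi=\partial_r(\sqrt r\,\psi)\mp\sqrt r\,\psi_t,\\
\|\vec\psi\|^2=\int_0^\infty q\,\frac{dr}r,\qquad P(\psi)=\int_0^\infty|\psi|^p\,\frac{dr}r,\qquad E(\vec\psi)=\frac12\|\vec\psi\|^2-\frac1pP(\psi).
\end{gather*}
Let $\EEE$ be the Hilbert space of pairs with $\|\vec\psi\|<\infty$. In the variable $\log r$, its first factor is $H^1(\RR)$. An integration by parts shows that, up to a constant factor, $\vec u\mapsto r^k\vec u$ is an isometry from the radial subspace of $\HHH$ onto $\EEE$ that turns the energy into $E$. With $L^2=L^2(dr)$, we have in the same way
\begin{equation}
\label{norms}
\|\psi\|_{L^\infty}\lesssim\|\vec\psi\|\approx\sum_\pm\|D_\pm\psi\|_{L^2},
\qquad\text{and pointwise}\quad q\lesssim\psi^2+r\sum_\pm|D_\pm\psi|^2.
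\end{equation}
If $\vec\psi(t)$ is bounded in $\EEE$ on an interval $I$ and $K\subset(0,\infty)$ is a compact interval, then $\psi(t)$ is bounded in $H^1(K)$ and Lipschitz in $t$ with values in $L^2(K)$. By interpolation,
\begin{equation}
\label{holder}
\|\psi\|_{C^{1/2}(I\times K)}\leq C_K\sup_{t\in I}\|\vec\psi(t)\|.
\end{equation}
Finally, $Q=r^kW$, $Q_\lambda=Q(\cdot/\lambda)=r^kW_{(\lambda)}$, and $\vec Q_\lambda=(Q_\lambda,0)$. Constants may depend on $N$ and on the solution under consideration.

\subsection{Cauchy theory and free waves}
These are the only two results that we take from the literature.

\begin{theoint}[see \cite{KM,BCLPZ}]
\label{T:cauchy}
Each initial datum in $\HHH$ generates a unique maximal solution of \eqref{NLW}. The map $t\mapsto\vec u(t)\in\HHH$ is continuous and the energy is conserved. If $T_+<\infty$, then $\vec u(t)$ does not converge in $\HHH$ as $t\to T_+$.
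\end{theoint}

\begin{theoint}[Friedlander; see {\cite[Theorem 2.1]{DKM19}}]
\label{T:free}
For each $G\in L^2(\RR)$ there is a radial solution $v_L$ of the free wave equation, with data in $\HHH$, such that the functions
$$r^{\frac{N-1}2}\partial_tv_L-G(r-t),\qquad r^{\frac{N-1}2}\partial_rv_L+G(r-t),\qquad r^{\frac{N-3}2}v_L$$
tend to $0$ in $L^2((0,\infty),dr)$ as $t\to+\infty$.
\end{theoint}

\subsection{Conservation laws and stationary solutions}
\label{SS:laws}
Let
$$e=\frac r2(\psi_t^2+\psi_r^2)+\frac{F(\psi)}r,\qquad H=\frac{r^2}2(\psi_t^2+\psi_r^2)-F(\psi).$$
Multiplying \eqref{eq_psi} by $r\psi_t$, $r^2\psi_r$ and $r^2\psi_r+\frac r2\psi$, we find
\begin{align}
\label{energy}
\partial_te&=\partial_r(r\psi_t\psi_r),\\
\label{momentum}
\partial_t(r^2\psi_t\psi_r)&=\partial_rH-r\psi_t^2,\\
\label{virial}
\partial_t\Big(r^2\psi_t\psi_r+\frac r2\psi\psi_t\Big)&=\partial_r\Big(H+\frac r2\psi\psi_r\Big)-\frac{q-|\psi|^p}{2r}.
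\end{align}
These identities hold in the sense of distributions on $\{r>0\}$ for every bounded solution in $H^1_{\loc}$. Indeed $\psi_{tt}-\psi_{rr}\in L^2_{\loc}$, so one may mollify $\psi$ and pass to the limit. For bounded $\psi$ we have $r|e|+|H|\lesssim q$.

Let $\psi\not\equiv0$ be a stationary solution with $(\psi,0)\in\EEE$. By \eqref{momentum}, $H$ is constant. Being integrable for $dr/r$, it is zero. The maximum of $|\psi|$ is therefore the unique positive zero of $F$. This applies to $Q$ as well, so uniqueness for the equation $(r\partial_r)^2\psi=f(\psi)$ gives $\psi=\pm Q_\lambda$. Testing this equation against $Q$, we also get $\|\vec Q\|^2=P(Q)$.

\subsection{Integration along characteristics}
Equation \eqref{eq_psi} is equivalent to each of the two equations
\begin{equation}
\label{transport}
(\partial_r\pm\partial_t)D_\pm\psi=(\partial_r^2-\partial_t^2)(\sqrt r\,\psi)=r^{-3/2}g(\psi),\qquad g(\psi)=\kappa\psi-|\psi|^{2/k}\psi.
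\end{equation}
When $\psi$ is bounded, the right-hand side is integrable along the characteristics as $r\to\infty$. We therefore set, for $h$ bounded along these lines,
$$\III_\pm[h](t,r)=\int_0^\infty\frac{h(t\pm\sigma,r+\sigma)}{(r+\sigma)^{3/2}}\,d\sigma.$$
Then $(\partial_r\pm\partial_t)\III_\pm[h]=-r^{-3/2}h$ and $|\III_\pm[h]|\leq2r^{-1/2}\sup|h|$.

\begin{lemma}
\label{L:representation}
Let $\psi$ solve \eqref{eq_psi} on a time interval $I$, with $\vec\psi:I\to\EEE$ continuous and bounded. Extend $\psi$ by zero to $\Omega$. There exist $G_\pm\in L^2(\RR)$ such that, for all $t\in I$ and almost all $r>0$,
\begin{equation}
\label{representation}
D_\pm\psi(t,r)=G_\pm(t\mp r)-\III_\pm[g(\psi)](t,r).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{transport}, $D_+\psi+\III_+[g(\psi)]$ is annihilated by $\partial_r+\partial_t$ on $I\times(0,\infty)$. It is continuous in $t$ with values in $L^2_{\loc}$, so it equals $G_+(t-r)$ for some $G_+\in L^2_{\loc}(-\infty,\sup I)$. Let $K$ be a compact subset of $(-\infty,\sup I)$, and let $t\to\sup I$ with $t-r\in K$. Then $\III_+[g(\psi)](t,r)\to0$ uniformly: either $r\to\infty$, or $r$ stays away from $0$ and the interval of integration shrinks to a point. Hence $\|G_+\|_{L^2(K)}\leq\sup_t\|D_+\psi(t)\|_{L^2}$, and the extension of $G_+$ by zero is in $L^2(\RR)$. Reversing time gives $G_-$.
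\end{proof}

\section{Rigidity of non-radiative solutions}
\label{S:rigidity}

This section contains the proof of Theorem \ref{T:rigidity}. We first restate its hypotheses for $\psi=r^kU$.

\begin{defi}
\label{D:nonradiative}
A locally Lipschitz solution $\psi$ of \eqref{eq_psi} on $\Omega$ is \emph{totally non-radiative} if $q\in L^\infty(\Omega)$ and $\vec\psi\in L^\infty(\RR,\EEE)$.
\end{defi}

We fix such a solution for the whole section. The function $D_\pm\psi+\III_\pm[g(\psi)]$ depends only on $t\mp r$ and is $O(r^{-1/2})$. It is thus zero:
\begin{equation}
\label{integral}
D_\pm\psi=-\III_\pm[g(\psi)].
\end{equation}
The right-hand side is continuous, so $\psi\in C^1(\Omega)$. By Fatou's lemma, the bound on $\|\vec\psi(t)\|$ then holds for every $t$.

\subsection{Pointwise bounds}
For $R>0$ and $s\geq0$, let
$$\Gamma_{R,s}=\{(t,r)\;:\;r\geq R,\ |t|\leq r+s\},\qquad b(R)=\sup_{\Gamma_{R,0}}|\psi|.$$
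If $(t,r)\in\Gamma_{R,s}$, then both half-lines $(t\pm\sigma,r+\sigma)$, $\sigma\geq0$, stay in $\Gamma_{R,s}$. The ratio $|t|/r$ is bounded on $\Gamma_{R,s}$.

\begin{lemma}
\label{L:pointwise}
We have $b(R)\to0$ as $R\to\infty$, and
\begin{equation}
\label{pointwise}
q(t,r)\leq Ce^{C|t|/r}\,b(r)^2\quad\text{on }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_n\to\infty$ and $\psi_n(t,r)=\psi(\mu_nt,\mu_nr)$. Since $q[\psi_n]$ is uniformly bounded, a subsequence converges locally uniformly to some $\Psi$. Each $\psi_n$ satisfies \eqref{integral}. By dominated convergence, so does $\Psi$, and $\nabla\psi_n\to\nabla\Psi$ pointwise. For every $a>0$,
$$\int_a^\infty q[\psi_n](0,r)\frac{dr}r=\int_{a\mu_n}^\infty q[\psi](0,r)\frac{dr}r\longrightarrow0.$$
Thus $\sqrt r\,\Psi$ solves the one-dimensional wave equation \eqref{transport} with zero Cauchy data on $\{t=0,\ r>0\}$. By d'Alembert's formula and Gr\"onwall's lemma, $\Psi=0$ for $r\geq|t|$. It follows that $\max_{|t|\leq r}|\psi(t,r)|\to0$ as $r\to\infty$, which is the first assertion.

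Fix $R$ and let $y(s)=\sup_{\Gamma_{R,s}}|\psi|$. Since $|g(\psi)|\lesssim|\psi|$, \eqref{integral} gives
\begin{equation}
\label{bound_D}
|D_\pm\psi|\leq Cr^{-1/2}y(s)\quad\text{on }\Gamma_{R,s}.
\end{equation}
Let $r\geq R$ and $t=r+s$ with $s>0$. The derivative of $\sqrt r\,\psi$ along the segment $(t-\sigma,r+\sigma)$, $0\leq\sigma\leq s/2$, is $D_+\psi$. The point of parameter $\sigma$ belongs to $\Gamma_{R,s-2\sigma}$. Therefore
$$\sqrt r\,|\psi(t,r)|\leq\sqrt{r+s/2}\;y(0)+\frac C{\sqrt r}\int_0^{s/2}y(s-2\sigma)\,d\sigma.$$
Negative times are treated in the same way with $D_-$. We obtain
$$y(s)\leq\Big(1+\frac sR\Big)y(0)+\frac CR\int_0^sy(\sigma)\,d\sigma,$$
so $y(s)\leq e^{Cs/R}b(R)$ by Gr\"onwall's lemma. Every point $(t,r)$ belongs to $\Gamma_{r,|t|}$, so \eqref{pointwise} follows from \eqref{bound_D} and \eqref{norms}.
\end{proof}

\subsection{Linear limits at infinity}
In this subsection $0\leq\alpha<\beta$ and $\zeta(r)=\max(r^{-\alpha},r^{-\beta})$.

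\begin{lemma}
\label{L:linear}
Let $\phi\in C^1(\Omega)$ satisfy $|\phi|\leq Ce^{C|t|/r}\zeta(r)$ and
\begin{equation}
\label{linear}
D_\pm\phi=-\kappa\,\III_\pm[\phi].
\end{equation}
Then $\phi$ is a linear combination of the monomials $t^jr^{2i-k}$, where $i,j\geq0$ are integers and the degree $j+2i-k$ belongs to $[-\beta,-\alpha]$. If $\phi\not\equiv0$, a monomial with $i=0$ has a nonzero coefficient.
\end{lemma}

\begin{proof}
We show by induction on $n$ that $\partial_t^n\phi$ is $C^1$, solves \eqref{linear}, and satisfies $M_n:=\sup_{\Gamma_{R,s}}r^n|\partial_t^n\phi|<\infty$ for all $R,s$. This is true for $n=0$. If it is true for $n$, then \eqref{linear} yields
\begin{equation}
\label{gain}
\max\Big(\big|\partial_t(\sqrt r\,\partial_t^n\phi)\big|,\big|\partial_r(\sqrt r\,\partial_t^n\phi)\big|\Big)\leq\frac{\kappa M_n}{n+\frac12}\,r^{-n-\frac12}\quad\text{on }\Gamma_{R,s}.
\end{equation}
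Hence $M_{n+1}<\infty$. We may then differentiate under the integral sign, so $\partial_t^{n+1}\phi$ solves \eqref{linear} in the sense of distributions. The right-hand side is continuous, so this function is $C^1$.

For $n\geq1$, we integrate the bound \eqref{gain} on the $r$-derivative from $r$ to $\infty$ and get
\begin{equation}
\label{absorb}
M_n\leq\frac{\kappa}{n^2-\frac14}\,M_n.
\end{equation}
Thus $M_n=0$ for $n>k$. Consequently $\phi=\sum_{0\leq j\leq k}t^j\phi_j(r)$, and $\phi_j=O(r^{-j})$ at infinity because $M_j<\infty$. By \eqref{linear},
\begin{equation}
\label{free}
\phi_{tt}=L\phi,\qquad L=\partial_r^2+\frac1r\partial_r-\frac{k^2}{r^2},
\end{equation}
that is, $L\phi_j=(j+2)(j+1)\phi_{j+2}$. We have $Lr^a=(a^2-k^2)r^{a-2}$, and the factor $a^2-k^2$ is nonzero for $-k<a\leq0$. The kernel of $L$ is spanned by $r^{-k}$ and $r^k$, and the second function is excluded by the bound at infinity. By descending induction on $j$, each $\phi_j$ is a combination of the powers $r^{2i-k}$ with $i\geq0$ and $2i-k\leq-j$.

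For fixed $(t,r)$ we have $\phi(\mu t,\mu r)=O(\zeta(\mu))$. Letting $\mu\to0$ and $\mu\to\infty$ shows that only degrees in $[-\beta,-\alpha]$ occur. Finally, if $i$ is the smallest index that occurs, the coefficient of $r^{2i-k-2}$ in \eqref{free} gives $(2i-k)^2=k^2$. Since $2i-k\leq0$, this forces $i=0$.
\end{proof}

\begin{lemma}
\label{L:blowdown}
Suppose that $R^\alpha b(R)\to0$ as $R\to\infty$ and that $R^\beta b(R)$ is unbounded. Then there are positive sequences $r_n$, $a_n$ such that the functions $\phi_n(t,r)=a_n^{-1}\psi(r_nt,r_nr)$ satisfy
\begin{equation}
\label{bound_phin}
q[\phi_n]\leq Ce^{C|t|/r}\zeta(r)^2
\end{equation}
and converge pointwise, together with their first derivatives, to a nonzero function $\phi$ as in Lemma \ref{L:linear}.
\end{lemma}

\begin{proof}
Let $\omega_n(r)=r^\alpha\min(r,n)^{\beta-\alpha}$. On $\{r\geq|t|\}$, the function $\omega_n|\psi|$ tends to $0$ as $r\to0$ and as $r\to\infty$. Let $(t_n,r_n)$ be a point where it is maximal, and let $a_n=|\psi(t_n,r_n)|$. The maximum tends to infinity with $n$ and $\psi$ is bounded. Hence $r_n\to\infty$ and $a_n\leq b(r_n)\to0$. Since $\omega_n(r_n)\leq\zeta(r)\,\omega_n(r_nr)$ and $\zeta$ is nonincreasing,
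\begin{equation}
\label{peak}
b(r_nr)\leq a_n\zeta(r)\quad\text{for all }r>0.
\end{equation}
With \eqref{pointwise}, this gives \eqref{bound_phin}. A subsequence of $\phi_n$ therefore converges locally uniformly to some $\phi$, and $\max_{|t|\leq1}|\phi(t,1)|=1$. By \eqref{integral},
$$D_\pm\phi_n=-\III_\pm\big[(\kappa-|a_n\phi_n|^{2/k})\phi_n\big].$$
The $\phi_n$ are uniformly bounded on each $\Gamma_{R,s}$. Dominated convergence gives \eqref{linear} and the convergence of the derivatives.
\end{proof}

\subsection{A monotonicity formula}

\begin{lemma}
\label{L:monotonicity}
Let $T>0$ and $\tau=T+|t|$. With a constant independent of $T$,
\begin{multline}
\label{monotonicity}
\int_{\RR}\int_0^{\tau/2}\Big(\psi_t+\sgn(t)\frac r\tau\psi_r\Big)^2\,\frac{r\,dr\,dt}\tau\\
\lesssim\frac1{T^2}\int_0^{T/2}q(0,r)\,r\,dr+\int_{\RR}q\Big(t,\frac\tau2\Big)\frac{dt}\tau.
\end{multline}
\end{lemma}

\begin{proof}
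We work first in the region $t\geq0$, $0<r\leq\tau/2$. Let $\rho=\sqrt{\tau^2-r^2}$ and
$$X^0=\Big(\frac\tau\rho-1\Big)e+\frac{r^2\psi_t\psi_r}\rho,\qquad X^1=\Big(\frac\tau\rho-1\Big)r\psi_t\psi_r+\frac H\rho.$$
We have $\nabla_{t,r}(\tau/\rho)=\rho^{-3}(-r^2,\tau r)$ and $\nabla_{t,r}(1/\rho)=\rho^{-3}(-\tau,r)$. By \eqref{energy} and \eqref{momentum},
\begin{align*}
\partial_tX^0-\partial_rX^1&=-\frac r{\rho^3}\big(re+H+2\tau r\psi_t\psi_r+\rho^2\psi_t^2\big)\\
&=-\frac r{\rho^3}(\tau\psi_t+r\psi_r)^2,
\end{align*}
because $F$ cancels in the sum $re+H=r^2(\psi_t^2+\psi_r^2)$.

Integrate this identity over $\{0\leq t\leq S,\ \eps\leq r\leq\tau/2\}$. The divergence theorem applies, since $X^0$, $X^1$ and the right-hand side are continuous. From $0\leq\tau/\rho-1\lesssim r^2/\tau^2$ we get $|X^0|+|X^1|\lesssim q/\tau$. We consider the four sides in turn.

The side $r=\eps$ contributes at most $CT^{-1}\int_0^Sq(t,\eps)\,dt$. This tends to $0$ along a sequence $\eps\to0$, since $\int_0^\infty\int_0^Sq\,dt\,\frac{dr}r<\infty$.

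The side $t=S$ contributes at most $C\int_0^{1/2}q(S,\theta(T+S))\,d\theta$. This tends to $0$ as $S\to\infty$, by Lemma \ref{L:pointwise} and bounded convergence.

The sides $t=0$ and $r=\tau/2$ remain, and we obtain
\begin{multline*}
\int_0^\infty\!\!\int_0^{\tau/2}\frac{(\tau\psi_t+r\psi_r)^2}{\rho^3}\,r\,dr\,dt\leq\int_0^{T/2}\frac{r^2(\psi_t\psi_r)(0,r)}{\sqrt{T^2-r^2}}\,dr\\
+\frac C{T^2}\int_0^{T/2}q(0,r)\,r\,dr+C\int_0^\infty q\Big(t,\frac\tau2\Big)\frac{dt}\tau.
\end{multline*}
Add the same inequality for $\psi(-t,r)$. The first terms on the right cancel. Since $\rho\leq\tau$, we get \eqref{monotonicity}.
\end{proof}

\subsection{Proof of the rigidity theorem}
\label{SS:proof_rigidity}
We now use that $N\geq5$ is odd, that is, $k\in\{\frac32,\frac52,\ldots\}$. The degrees in Lemma \ref{L:linear} then belong to $\frac12+\ZZ$.

\setcounter{step}{0}
\begin{step}[A first decay estimate]
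We have $b(R)\lesssim R^{-1/3}$. Otherwise Lemma \ref{L:blowdown} would apply with $(\alpha,\beta)=(0,\frac13)$. This is impossible, because $[-\frac13,0]$ does not meet $\frac12+\ZZ$.
\end{step}

\begin{step}[Improved decay]
We claim that
\begin{equation}
\label{decay}
b(R)\lesssim R^{-3/4}.
\end{equation}
If not, Lemma \ref{L:blowdown} applies with $(\alpha,\beta)=(\frac14,\frac34)$. The limit $\phi$ is homogeneous of degree $-\frac12$ and contains a term $c\,t^{k-1/2}r^{-k}$ with $c\neq0$. Hence, for $0<t<1$ and $r\to0$,
\begin{equation}
\label{singular}
(1+t)\phi_t+r\phi_r=c\,t^{k-\frac32}\Big(k-\frac12-\frac t2\Big)r^{-k}+O(r^{2-k}).
\end{equation}
Both sides of \eqref{monotonicity} are quadratic in $\psi$ and invariant by scaling. Taking $T=r_n$ and dividing by $a_n^2$, we see that $\phi_n$ satisfies \eqref{monotonicity} with $T=1$ and the same constant. By \eqref{bound_phin}, the right-hand side is at most
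$$C\int_0^{1/2}r^{-3/2}\,r\,dr+C\int_1^\infty\tau^{-1/2}\,\frac{d\tau}\tau<\infty.$$
Fatou's lemma gives
$$\int_0^1\int_0^{1/2}\big((1+t)\phi_t+r\phi_r\big)^2\,r\,dr\,dt<\infty.$$
This contradicts \eqref{singular}, since $r^{1-2k}$ is not integrable at $0$.
\end{step}

\begin{step}[Conclusion]
\label{St:conclusion}
By \eqref{decay} and \eqref{pointwise}, the right-hand side of \eqref{monotonicity} is $O(T^{-3/2})$. Multiply \eqref{monotonicity} by $T$ and let $T\to\infty$. At each point, $T/\tau\to1$ and $r/\tau\to0$. By Fatou's lemma,
$$\iint_\Omega\psi_t^2\,r\,dr\,dt=0.$$
Thus $\psi$ is stationary. By Subsection \ref{SS:laws}, $\psi=0$ or $\psi=\pm Q_\lambda$. Theorem \ref{T:rigidity} is proved.\qed
\end{step}

\begin{remark}
Let $u$ be a radial solution on $\RR$, bounded in $\HHH$, such that $\int_{|x|>|t|-A}|\nabla_{t,x}u|^2\,dx\to0$ as $t\to\pm\infty$ for every $A$. Then $G_\pm=0$ in Lemma \ref{L:representation}, so \eqref{gradient} holds and $u$ is stationary. This recovers \cite[Theorem 2]{DKM23}.
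\end{remark}

\section{Reduction to the rigidity theorem}
\label{S:reduction}

\subsection{Setting}
Let $u$ be as in Theorem \ref{T:resolution} and $\psi=r^ku$. To treat the two cases together, we translate the blow-up time, if there is one, to $0$. The solution is then defined on $I=[0,\infty)$ with $T_+=\infty$ (the global case), or on $I=[-T_0,0)$ with $T_+=0$ (the blow-up case). In both cases the claim on the largest scale becomes $\lambda_1(t)/|t|\to0$. We extend $\psi$ by zero outside $\overline I$, and we let $G_\pm$ be given by Lemma \ref{L:representation}.

In the blow-up case, as $t\to0$, $\psi(t)$ converges locally uniformly on $(0,\infty)$ by \eqref{holder}, and $D_\pm\psi(t)$ converges in $L^2_{\loc}(0,\infty)$ by \eqref{representation}. These limits define a pair $\vec\psi(0)$, which belongs to $\EEE$ by Fatou's lemma. So in both cases $\vec\psi(0)\in\EEE$ is defined, and \eqref{representation} holds on $\overline I$.

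\subsection{Limits of rescaled solutions}

\begin{prop}
\label{P:limits}
\mbox{}
\begin{enumerate}
\item[(a)] Let $t_n\in I$, $t_n\to T_+$, and $0<\mu_n=o(|t_n|)$. A subsequence of $\psi(t_n,\mu_n\cdot)$ converges locally uniformly on $(0,\infty)$ to $0$ or to some $\pm Q_\lambda$.
\item[(b)] Let $\mu_n>0$, $\mu_n\to T_+$. Then $\psi(\mu_nt,\mu_nr)\to0$ locally uniformly on $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (b), put $t_n=0$. The functions $\psi_n(t,r)=\psi(t_n+\mu_nt,\mu_nr)$ solve \eqref{eq_psi} on the intervals $(\overline I-t_n)/\mu_n$. These exhaust an interval $I_\infty$, which is $\RR$ in case (a) and a closed half-line with endpoint $0$ in case (b). By \eqref{holder}, a subsequence converges locally uniformly on $I_\infty\times(0,\infty)$ to a bounded distributional solution $\Psi$, and $\vec\Psi\in L^\infty(I_\infty,\EEE)$ by weak compactness. By \eqref{representation},
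$$|D_\pm\psi_n(t,r)|\leq\sqrt{\mu_n}\,\big|G_\pm\big(t_n+\mu_n(t\mp r)\big)\big|+Cr^{-1/2}.$$
For all $G\in L^2(\RR)$ and $A>0$ we have
$$\int_{-A}^A\sqrt{\mu_n}\,|G(t_n+\mu_ns)|\,ds\longrightarrow0.$$
Indeed, the integral is at most $\sqrt{2A}\,\|G\|_{L^2}$, so we may assume that $G$ is bounded with compact support. The claim is then clear, because $\mu_n\to0$, or $\mu_n\to\infty$, or $t_n-A\mu_n\to\infty$. It follows that $|D_\pm\Psi|\leq Cr^{-1/2}$, so $q[\Psi]$ is bounded.

In case (a), $\Psi$ is totally non-radiative, and Theorem \ref{T:rigidity} gives the result.

In case (b), $\int_Kq[\psi_n](0,r)\frac{dr}r\to0$ for each compact $K\subset(0,\infty)$, since $\vec\psi(0)\in\EEE$ and $\mu_n$ tends to $0$ or $\infty$. Hence $\Psi(0)=0$, and the boundary terms at $t=0$ in the weak formulation of \eqref{eq_psi} disappear in the limit. The extension of $\Psi$ by zero is therefore a totally non-radiative solution on $\Omega$. By Theorem \ref{T:rigidity} it is stationary, hence zero.
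\end{proof}

\subsection{Extraction of the radiation term}
In the blow-up case, let $\vec\psi^*(t)=\vec\psi(0)$. In the global case, let $\vec\psi^*(t)=r^k\vec v_L(t)$, where $v_L$ is given by Theorem \ref{T:free} with $G(s)=-\frac12G_+(-s)$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. The interior part of the solution is the pair
$$\vec\xi(t)=\chi(r/|t|)\,\vec\psi(t),$$
whose first component we denote by $\xi(t)$.

\begin{prop}
\label{P:radiation}
As $t\to T_+$,
\begin{gather}
\label{selfsimilar}
\int_{\theta|t|}^{|t|/2}q(t,r)\frac{dr}r+\sup_{r\geq\theta|t|}|\xi(t,r)|\longrightarrow0\quad\text{for all }\theta\in(0,\tfrac12),\\
\label{exterior}
\big\|\vec\psi(t)-\vec\psi^*(t)-\vec\xi(t)\big\|\longrightarrow0,
\end{gather}
and $E(\vec\xi(t))$ has a finite limit.
\end{prop}

\begin{proof}
Rescale \eqref{representation} by $|t|$. Proposition \ref{P:limits} (b) and dominated convergence show that, for $0<\theta<A$,
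\begin{equation}
\label{middle}
\big\|D_\pm\psi(t,r)-G_\pm(t\mp r)\big\|_{L^2(\theta|t|,A|t|)}+\sup_{\theta|t|\leq r\leq A|t|}|\psi(t,r)|\longrightarrow0.
\end{equation}
Since $G_\pm(t\mp r)\to0$ in $L^2(0,|t|/2)$, \eqref{selfsimilar} follows from \eqref{norms}.

Let $Y_\pm(t,r)=G_\pm(t\mp r)$ in the global case and $Y_\pm(t,r)=D_\pm\psi(0,r)$ in the blow-up case. Then
\begin{equation}
\label{Y}
\|D_\pm\psi^*(t)-Y_\pm(t)\|_{L^2}+\|Y_\pm(t)\|_{L^2(0,|t|/2)}\longrightarrow0.
\end{equation}
In the global case this uses Theorem \ref{T:free} and the fact that $G_-(t+r)\to0$ in $L^2(0,\infty)$. We next prove that
\begin{equation}
\label{outside}
\|D_\pm\psi(t)-Y_\pm(t)\|_{L^2(|t|/4,\infty)}\longrightarrow0.
\end{equation}
Fix $A\geq2$. On $(|t|/4,A|t|)$ the convergence follows from \eqref{middle}, since in the blow-up case both $G_\pm(t\mp r)$ and $Y_\pm$ tend to $0$ in $L^2(0,A|t|)$. For $r>A|t|$, we integrate \eqref{transport} between the times $0$ and $t$. As $\|r^{-3/2}g(\psi(s))\|_{L^2(R,\infty)}\lesssim1/R$ for all $s$ and $R$, Minkowski's inequality gives
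$$\big\|D_\pm\psi(t,r)-D_\pm\psi(0,r\mp t)\big\|_{L^2(A|t|,\infty)}\lesssim\frac1{A-1}.$$
Moreover, $D_\pm\psi(0,r\mp t)-Y_\pm(t,r)\to0$ in $L^2(A|t|,\infty)$. In the global case each of the two terms tends to $0$, and in the blow-up case this is the continuity of translations in $L^2$. Letting $A\to\infty$, we obtain \eqref{outside}.

The image of the pair $\vec\psi-\vec\xi$ under $D_\pm$ is
$$\big(1-\chi(r/|t|)\big)D_\pm\psi-|t|^{-1}\chi'(r/|t|)\sqrt r\,\psi.$$
The last term tends to $0$ in $L^2$ by \eqref{middle}. So \eqref{exterior} follows from \eqref{Y}, \eqref{outside} and \eqref{norms}.

By \eqref{selfsimilar} and then \eqref{exterior},
$$E(\vec\psi)=E(\vec\xi)+E(\vec\psi-\vec\xi)+o(1)=E(\vec\xi)+E(\vec\psi^*)+o(1).$$
The left-hand side is conserved. In the blow-up case $E(\vec\psi^*)$ is constant. In the global case $\|\vec\psi^*\|$ is constant, and $P(\psi^*)\lesssim\int(\psi^*)^2\frac{dr}r\to0$ by Theorem \ref{T:free}. Hence $E(\vec\xi(t))$ converges.
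\end{proof}

\section{End of the proof}
\label{S:end}

In view of \eqref{exterior}, it remains to decompose $\vec\xi(t)$ into solitons.

\setcounter{step}{0}
\begin{step}[Decomposition in the uniform norm]
\label{St:uniform}
Let $t_n\to T_+$ be any sequence. For any $\mu_n>0$, a subsequence of $\xi(t_n,\mu_n\cdot)$ converges locally uniformly to $0$ or to some $\pm Q_\lambda$. This is Proposition \ref{P:limits} (a) if $\mu_n/|t_n|\to0$, and it follows from \eqref{selfsimilar} if $\mu_n\gtrsim|t_n|$.

Suppose that, along a subsequence, we have found $J\geq0$ signs $\iota_j$ and sequences $\lambda_{j,n}$, with $|\log(\lambda_{i,n}/\lambda_{j,n})|\to\infty$ for $i\neq j$, such that $\xi(t_n,\lambda_{j,n}\cdot)\to\iota_jQ$ locally uniformly. This convergence also holds weakly in the first factor of $\EEE$. Setting
$$\vec h_n=\vec\xi(t_n)-\sum_{j=1}^J\iota_j\vec Q_{\lambda_{j,n}}$$
and expanding the square, we get
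\begin{equation}
\label{pythagoras}
\|\vec h_n\|^2=\|\vec\xi(t_n)\|^2-J\|\vec Q\|^2+o(1).
\end{equation}
In particular $J$ is bounded by a constant depending only on $u$.

If the first component $h_n$ does not tend to $0$ uniformly, we extract again and choose $\mu_n$ with $|h_n(\mu_n)|\geq c>0$. Since $h_n(\lambda_{j,n}\cdot)\to0$ locally uniformly, we have $|\log(\mu_n/\lambda_{j,n})|\to\infty$ for each $j$. Hence $|\xi(t_n,\mu_n)|\geq c/2$ for large $n$, and a subsequence of $\xi(t_n,\mu_n\cdot)$ converges to some $\pm Q_\lambda$. We can then add the sequence $\lambda\mu_n$ to the list.

After finitely many steps $\|h_n\|_{L^\infty}\to0$, and we order the scales so that $\lambda_{j+1,n}/\lambda_{j,n}\to0$. Then
\begin{equation}
\label{potential}
P(h_n)\lesssim\|h_n\|_{L^\infty}^{p-2}\|\vec h_n\|^2\longrightarrow0,\qquad\text{so}\quad P(\xi(t_n))\longrightarrow JP(Q).
\end{equation}
Thus all limit values, as $t\to T_+$, of the bounded continuous function $P(\xi(t))$ lie in the discrete set $P(Q)\ZZ$. By the intermediate value theorem there is only one. The integer $J$ is therefore independent of the sequence, and
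\begin{equation}
\label{quantization}
\lim_{t\to T_+}P(\xi(t))=JP(Q)=J\|\vec Q\|^2.
\end{equation}
\end{step}

\begin{step}[Convergence in the energy space]
\label{St:energy}
Since $E(\vec\xi(t))$ and $P(\xi(t))$ converge, $\|\vec\xi(t)\|^2-P(\xi(t))$ has a limit $\ell$. We show that $\ell=0$. Let
$$Z(t)=\int_0^\infty\chi(r/|t|)\Big(r^2\psi_t\psi_r+\frac r2\psi\psi_t\Big)\,dr.$$
We test \eqref{virial} against $\chi(r/|t|)\big(1-\chi(r/\eps)\big)$ and let $\eps\to0$. The error due to the second factor is $O\big(\int_0^\eps q\,\frac{dr}r\big)$, which tends to $0$ in $L^1_{\loc}(dt)$. The terms supported in $|t|/4\leq r\leq|t|/2$ tend to $0$ as $t\to T_+$ by \eqref{selfsimilar}. So $Z$ is locally Lipschitz and
$$Z'(t)=-\frac12\big(\|\vec\xi(t)\|^2-P(\xi(t))\big)+o(1)=-\frac\ell2+o(1).$$
On the other hand, for every $\theta\in(0,\frac12)$,
$$\frac{|Z(t)|}{|t|}\lesssim\frac1{|t|}\int_0^{|t|/2}q\,dr\leq\theta\|\vec\psi(t)\|^2+\int_{\theta|t|}^{|t|/2}q\,\frac{dr}r,$$
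so $Z(t)=o(|t|)$ by \eqref{selfsimilar}. Whether $T_+$ is $0$ or $\infty$, these two facts force $\ell=0$. By \eqref{quantization}, $\|\vec\xi(t)\|^2\to J\|\vec Q\|^2$. By \eqref{pythagoras}, the remainder in Step \ref{St:uniform} satisfies $\|\vec h_n\|\to0$.
\end{step}

\begin{step}[Choice of the scaling parameters]
For $t$ close to $T_+$ and $1\leq j\leq J$, \eqref{quantization} allows us to choose $\lambda_j(t)>0$ such that
\begin{equation}
\label{def_lambda}
\int_{\lambda_j(t)}^\infty|\xi(t,r)|^p\,\frac{dr}r=(j-1)P(Q)+\int_1^\infty Q^p\,\frac{dr}r.
\end{equation}
Along a subsequence as in Step \ref{St:uniform}, \eqref{potential} gives, for every $a>0$,
$$\int_{a\lambda_{j,n}}^\infty|\xi(t_n,r)|^p\,\frac{dr}r\longrightarrow(j-1)P(Q)+\int_a^\infty Q^p\,\frac{dr}r.$$
The limit is strictly decreasing in $a$, so $\lambda_j(t_n)/\lambda_{j,n}\to1$ and $\xi(t_n,\lambda_j(t_n))\to\iota_jQ(1)$.

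Since $t_n$ was arbitrary, $|\xi(t,\lambda_j(t))|\to Q(1)>0$, whichever solution of \eqref{def_lambda} is chosen. For $t$ close to $T_+$, this solution is therefore unique and continuous in $t$, and the sign of $\xi(t,\lambda_j(t))$ is constant. So the signs $\iota_j$ do not depend on the sequence. Every sequence $t_n\to T_+$ has a subsequence to which Steps \ref{St:uniform} and \ref{St:energy} apply, and we conclude that
$$\lim_{t\to T_+}\bigg(\Big\|\vec\xi(t)-\sum_{j=1}^J\iota_j\vec Q_{\lambda_j(t)}\Big\|+\sum_{j=1}^{J-1}\frac{\lambda_{j+1}(t)}{\lambda_j(t)}\bigg)=0.$$
Together with \eqref{exterior}, this is the decomposition of Theorem \ref{T:resolution}, with $\vec v=r^{-k}\vec\psi^*$.

If $J\geq1$, then $|\xi(t,\lambda_1(t))|\to Q(1)$ and \eqref{selfsimilar} give $\lambda_1(t)/|t|\to0$. Finally, if we had $J=0$ in the blow-up case, $\vec u(t)$ would converge in $\HHH$, contrary to Theorem \ref{T:cauchy}. The proof of Theorem \ref{T:resolution} is complete.\qed
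\end{step}

\appendix
\section{The other space dimensions}

We show that Theorem \ref{T:rigidity} holds for $N=3$ and for even $N\geq4$. Sections \ref{S:reduction} and \ref{S:end} then give Theorem \ref{T:resolution} for all $N\geq3$, which is the range covered by \cite{DKM13} and \cite{JL} together. Let $\psi$ be totally non-radiative.

\subsection{Even dimensions}
Here $k\geq1$ is an integer. By Step \ref{St:conclusion} of Subsection \ref{SS:proof_rigidity}, it suffices to prove \eqref{decay}. The only degree to exclude is $0$, and we use the focusing sign to do so.

On $\{|t|\leq r\}$, write $r=e^s$ and $t=r\cos\theta$ with $0\leq\theta\leq\pi$. Equation \eqref{eq_psi} becomes $\partial_s(r\psi_r-t\psi_t)=\partial_\theta^2\psi+f(\psi)$, and $\partial_\theta\psi=-r\sin\theta\,\psi_t$ vanishes for $\theta\in\{0,\pi\}$. Hence the function
$$m(r)=\int_0^\pi(t\psi_t-r\psi_r)\cos k\theta\,d\theta$$
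satisfies $|m|\lesssim b$ and
\begin{equation}
\label{ode}
r\,m'(r)=\int_0^\pi|\psi|^{2/k}\psi\,\cos k\theta\,d\theta.
\end{equation}
A function $\phi$ as in Lemma \ref{L:linear} with $(\alpha,\beta)=(0,\frac34)$ is homogeneous of degree $0$. It solves $\partial_\theta^2\phi+k^2\phi=0$ with Neumann conditions, so $\phi=\gamma\cos k\theta$ on $\{|t|\leq r\}$. The corresponding value of $m$ is $\gamma k\int_0^\pi\cot\theta\,\sin2k\theta\,d\theta=k\pi\gamma$.

Suppose that \eqref{decay} fails, and take $\omega_n$, $r_n$, $a_n$ from the proof of Lemma \ref{L:blowdown} with these exponents. The limit has $|\gamma|=1$, so $|m(r_n)|\geq a_n$ for large $n$. Let $r_n'$ be a maximum point of $\omega_n|m|$. Then
$$\omega_n(r_n')|m(r_n')|\geq\omega_n(r_n)a_n=\max_{r\geq|t|}\omega_n|\psi|.$$
It follows that $r_n'\to\infty$, that $m(r_n')\to0$, and that \eqref{peak} holds with $(r_n',|m(r_n')|)$ in place of $(r_n,a_n)$. As in that proof, a subsequence of $\psi(r_n't,r_n'r)/m(r_n')$ converges, with its first derivatives, to a function as in Lemma \ref{L:linear}. The normalization now gives $\gamma=1/(k\pi)>0$. By \eqref{ode}, $m(r_n')\,m'(r_n')>0$ for large $n$. Since $\omega_n$ is nondecreasing, this contradicts the choice of $r_n'$.

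\subsection{Dimension three}
Here $g(\psi)=-\psi^5$. Fix $h\in\RR$ and let $\delta(t,r)=\psi(t+h,r)-\psi(t,r)$. Then $r\delta$ is bounded, and $D_\pm\delta=-\III_\pm[V\delta]$ with $|V|\lesssim\psi(t+h,r)^4+\psi(t,r)^4$. The computation leading to \eqref{absorb}, with $n=1$, gives
$$\sup_{\Gamma_{R,0}}r|\delta|\leq\frac43\,\sup_{\Gamma_{R,0}}|V|\;\sup_{\Gamma_{R,0}}r|\delta|.$$
By Lemma \ref{L:pointwise}, $V$ is small on $\Gamma_{R,0}$ for large $R$, so $\delta=0$ there. The Gr\"onwall argument of the same lemma, applied to $\delta$, shows that $\delta=0$ on $\{r\geq R\}$. Now $\sqrt r\,\delta$ solves a one-dimensional wave equation with a locally bounded potential. Uniqueness for this equation, with $r$ as the evolution variable, gives $\delta=0$ on $\Omega$. Hence $\psi$ is stationary.

\end{document}
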